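\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\prt}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\bt}{\boldsymbol{\tau}}
\newcommand{\bn}{\mathbf{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\norm}[1]{\Vert #1\Vert}
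\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\Part}[1]{\bigskip\begin{center}\textbf{#1}\end{center}}
\newcommand{\Step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{A cascade of boundary layers down to Kato's scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kato showed that the vanishing viscosity limit with no-slip boundary conditions is decided in a layer of width proportional to the viscosity $\nu$, far inside Prandtl's layer of width $\nu^{1/2}$. We show that flows with fixed smooth data reach this scale, up to factors $\nu^{o(1)}$. In any smooth bounded planar domain, for a large class of smooth initial velocities and a generic smooth force, both independent of $\nu$, there are viscosities $\nu\to0$ and times at which the velocity is bounded, the vorticity has size $\nu^{-1+o(1)}$, and both the wall friction and the rate of energy dissipation in Kato's layer have size $\nu^{o(1)}$. These exponents are the worst possible for bounded flows. The cause is the cascade of nested sublayers, of widths close to $\nu^{3/4},\nu^{7/8},\dots$, that was predicted by Grenier and Nguyen. We construct it to arbitrary depth.
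\end{abstract}

\maketitle

\begin{small}
\tableofcontents
\end{small}

\noindent
Let $\Omega\subseteq\R^2$ be a bounded domain with $C^\infty$ boundary $\Gamma$. A fluid of viscosity $\nu$ that sticks to $\Gamma$ obeys
\[
(NS)\quad\left\{\begin{array}{rl}
\prt_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+f,\quad \dv u=0&\text{in }\Omega,\\
u=0&\text{on }\Gamma,
\end{array}\right.
\]
while an ideal fluid obeys
\[
(EE)\quad\left\{\begin{array}{rl}
\prt_t\ol u+\ol u\cdot\nabla\ol u+\nabla\ol p=f,\quad \dv\ol u=0&\text{in }\Omega,\\
\ol u\cdot\bn=0&\text{on }\Gamma,
\end{array}\right.
\]
$\bn$ being the inward unit normal. Both start from the same smooth velocity $u_0$. It is not known whether
\[
(VV)\qquad u\to\ol u\ \text{ in }L^\infty(0,T;L^2(\Omega))\ \text{ as }\nu\to0.
\]

Two lengths compete in this problem. Prandtl's theory describes a layer of width $\nu^{1/2}$ in which the vorticity $\omega=\curl u$ has size $\nu^{-1/2}$. By Kato's theorem \cite{Kato}, a failure of ($VV$) requires gradients of size $\nu^{-1}$ in a layer of width $\nu$. One would like to know whether a flow with smooth data can come anywhere near this second scale. If it could not, then a bound $|\omega|\le C\nu^{-\alpha}$ with any $\alpha<1$ would prove ($VV$).

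Grenier and Nguyen \cite{GN2} proposed a way to get from one scale to the other. An instability of the Prandtl layer creates a sublayer of width $\nu^{3/4}$. That sublayer should be unstable in turn and create one of width $\nu^{7/8}$, and so on. We prove that this cascade occurs, to any depth. As a consequence, for generic smooth forces no bound of the kind just described holds.

We state the results in Section~\ref{S:Results}, after fixing notation and reviewing earlier work in Section~\ref{S:Background}. The proofs fall under two themes. The first is the construction of the layers. We define a layer in Section~\ref{S:Layers} and find an unstable Prandtl layer in Section~\ref{S:First}. In Section~\ref{S:Profiles} we show that a superposition of growing modes can give the sublayer almost any profile, in particular an unstable one. In Section~\ref{S:Step} we realize that sublayer in a solution to ($NS$). The second theme, in Sections~\ref{S:Proofs} and~\ref{S:Open}, is the passage to Kato's scale with a single force, and what this does and does not say about ($VV$). We do not decide ($VV$): our lower bounds hold at particular times, whereas Kato's condition is integrated in time.

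\section{Notation and earlier results}\label{S:Background}

\noindent
Let $r$ be the distance to $\Gamma$, let $\Gamma_\delta=\{x\in\Omega:r<\delta\}$, and let $s$ be arc length along $\Gamma$, with unit tangent $\bt$ chosen so that $(\bt,\bn)$ is positively oriented. We use $(s,r)$ as coordinates in a fixed collar $\Gamma_{r_0}$. With $\kappa$ the curvature and $g=1-\kappa r$,
\[
\nabla=g^{-1}\bt\,\prt_s+\bn\,\prt_r,\qquad
\nabla^\perp\psi:=\prt_r\psi\,\bt-g^{-1}\prt_s\psi\,\bn .
\]
We write $\cN(u)=\prt_tu+u\cdot\nabla u-\nu\Delta u$, and $\PP$ for the Leray projector. We fix a smooth $\zeta\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$.

The initial velocity $u_0\in C^\infty(\ol\Omega)$ is always divergence-free and tangent to $\Gamma$. We use the classical theory of ($NS$) in two dimensions (see \cite{Temam}). The solution is unique in the energy class. For fixed $\nu$ and $t>0$, parabolic regularity makes $f\mapsto u$ continuous from $C^1([0,T]\times\ol\Omega)$ to $C([t,T];C^1(\ol\Omega))$.

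Let $\cS$ be the space of smooth functions on $[0,\infty)$ that decrease rapidly with all their derivatives. A \emph{profile} is a real function $U$ with $U(0)=0$ and $U'\in\cS$, and profiles converge when their derivatives converge in $\cS$. A profile is \emph{unstable} if Rayleigh's equation
\begin{equation}\label{e:Rayleigh}
(\lambda+ikU)(\phi''-k^2\phi)=ikU''\phi
\end{equation}
has a nonzero solution $\phi\in H^2\cap H^1_0(0,\infty)$ for some $k>0$ and $\re\lambda>0$. Nonzero real multiples of an unstable profile are unstable.

Kelliher \cite{K07,K17} showed that Kato's criterion can be put in either of the forms
\begin{equation}\label{e:Kato}
(VV)\iff\nu\int_0^T\norm{\omega}_{L^2(\Gamma_\nu)}^2\,dt\to0
\iff\nu\int_0^T\!\!\int_\Gamma\omega\,\ol u\cdot\bt\to0 .
\end{equation}
He also showed in \cite{K17} that if ($VV$) holds and $\ol u$ slips on $\Gamma$, then $\omega$ is unbounded in $L^\infty(0,T;L^p)$ for each $p>1$. That paper, which asks how much vorticity collects near $\Gamma$ and in how thin a layer, is our starting point.

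Prandtl's scaling is correct for a short time when the data are analytic \cite{SC} or the initial vorticity vanishes near the wall \cite{Maekawa}. For analytic data in the half-plane, the wall vorticity is $O((\nu t)^{-1/2})$ \cite{NN}. In the other direction, Grenier \cite{Grenier} showed that Prandtl layers with unstable profiles are nonlinearly unstable. Grenier and Nguyen \cite{GN1,GN2} constructed the sublayer of width $\nu^{3/4}$ and followed it to amplitude one, as a first step toward the cascade. Bian and Grenier \cite{BG} obtained a secondary instability, of viscous type, in that sublayer. These results concern shear flows over a flat wall, with data that depend on $\nu$. We know of no construction that continues the cascade further. Numerically, enstrophy of order $\nu^{-1}$ is reported during a dipole--wall collision in \cite{NWKFS}. The recent computations of \cite{CB} find departures from Prandtl's scaling together with convergence to $\ol u$.

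We borrow from \cite{Grenier} the idea of building an approximate solution of high order on nearly the most unstable modes. Stacking instabilities at ever smaller scales, and leaving the errors to the force, is also the strategy of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} for Euler blowup. What allows us to iterate at a wall is the density statement in Lemma~\ref{L:Dense}, together with a notion of layer that reproduces itself.

\section{The vorticity reaches Kato's scale}\label{S:Results}

\noindent
Fix $T>0$. We allow any of the following choices of an initial velocity $u_0$ and a closed subspace $\cF$ of $C^\infty([0,T]\times\ol\Omega)^2$:
\begin{enumerate}
\item[(a)] $u_0=0$ on $\Gamma$, and $\cF$ consists of the forces with $\int_{\Gamma^0}f(0)\cdot\bt=0$, where $\Gamma^0$ is a fixed component of $\Gamma$;
\item[(b)] $u_0\cdot\bt$ has a simple zero on $\Gamma$, and $\cF$ consists of all smooth forces;
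\item[(c)] $u_0=0$, and $\cF$ consists of the forces vanishing to infinite order at $t=0$.
\end{enumerate}
In case (c) the data are compatible to all orders for every $\nu$.

\begin{theorem}\label{T:Main}
For every $f$ in a dense $G_\delta$ subset of $\cF$, there is a sequence $\nu\to0$, with times $t_\nu\to0$ satisfying $t_\nu=\nu^{o(1)}$, along which $u$ is uniformly bounded on $[t_\nu/2,t_\nu]\times\Omega$ and
\begin{equation}\label{e:Main}
\begin{gathered}
\norm{\omega(t_\nu)}_{L^\infty(\Omega)}=\nu^{-1+o(1)},\\
\nu\norm{\omega(t_\nu)}_{L^2(\Gamma_\nu)}^2=\nu^{o(1)},\qquad
\nu\norm{\omega(t_\nu)}_{L^1(\Gamma)}=\nu^{o(1)}.
\end{gathered}
\end{equation}
More generally, $\norm{\omega(t_\nu)}_{L^p(\Gamma_\nu)}=\nu^{-1+1/p+o(1)}$ for all $p\in[1,\infty]$.
\end{theorem}

Neither $u_0$ nor $f$ depends on $\nu$, and $f$ can be taken arbitrarily small. Because $t_\nu=\nu^{o(1)}$, these sizes are not those of an initial layer. At such times Prandtl's theory gives $\nu^{-1/2}$, $\nu$, and $\nu^{1/2}$ for the three quantities in \eqref{e:Main}, up to factors $\nu^{o(1)}$. The upper bounds in \eqref{e:Main} hold for every bounded solution (Lemma~\ref{L:Upper}), so the content is in the lower bounds.

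Theorem~\ref{T:Main} comes from a description of the flow. Let $\sum_ia_i(s)t^i$ be the Taylor series at $t=0$ of the Eulerian slip $\ol u\cdot\bt|_\Gamma$. Suppose that for some $m\ge0$ and $s_0$,
\begin{equation}\label{e:R}
a_i\equiv0\text{ for }i<m,\qquad a_m(s_0)=0,\qquad a_m'(s_0)\ne0,\qquad a_{m+1}(s_0)\ne0 .
\end{equation}
This says that a stagnation point starts to move along the wall, so that the slip reverses at the points it passes.

\begin{theorem}\label{T:Cascade}
Let $u_0$ and $f$ be smooth and satisfy \eqref{e:R}. Let $n,N\ge1$ and $\eps>0$. There are $c>0$, $\eta\in(0,\eps)$, unstable profiles $U_0,\dots,U_n$, and, for all small $\nu$, forces $f_\nu$ with
\[
\norm{f_\nu-f}_{C^N([0,T]\times\ol\Omega)}\le\nu^N,
\]
agreeing with $f$ to order $N$ at $t=0$, for which the solution to $(NS)$ has the following properties. With $t_\nu=\nu^\eta$, we have $|u|\le2\norm{u_0}_{L^\infty}+o(1)$ on $(0,t_\nu]\times\Omega$. There are closed sets $\Gamma\supseteq X_0\supseteq\dots\supseteq X_n$, amplitudes $A_i$, and widths $\delta_i$, with
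\[
|X_i|\ge\nu^\eps,\qquad A_i\ge\nu^\eps,\qquad
\nu^{\eps}\le\delta_i/\nu^{1-2^{-i-1}}\le\nu^{-\eps},
\]
such that
\begin{equation}\label{e:Nested}
A_i^{-1}u(t_\nu,s,\delta_iy)-U_i(y)\bt(s)\to0\qquad(0\le i\le n)
\end{equation}
uniformly for $s\in X_i$ and bounded $y$. Finally,
\begin{equation}\label{e:Inner}
|\omega(t_\nu,s,r)|\ge cA_n/\delta_n\qquad\text{for }s\in X_n,\ 0\le r\le c\delta_n .
\end{equation}
\end{theorem}

\Part{Theme I: Building the layers}

\section{What we mean by a layer}\label{S:Layers}

\noindent
Fix $\eta\in(0,1)$ and put $\theta=\nu^\eta$. From now on functions are families indexed by small $\nu$, except that profiles do not depend on $\nu$. We write
\[
\varphi\preceq B\quad\text{if}\quad|\varphi|\le C_\eps\nu^{-\eps}B\ \text{ for every }\eps>0 .
\]
Bounds on derivatives are meant for all orders, with constants depending on the order.

We will use the following \emph{interpolation principle}. Let $B_0\le B_1$ lie between two fixed powers of $\nu$. If $\varphi\preceq B_0$ on a unit box, and all derivatives of $\varphi$ are $\preceq B_1$ there, then all derivatives of $\varphi$ are $\preceq B_0$. This follows by taking $l$ large in
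$\norm{\varphi}_{C^k}\le C\norm{\varphi}_{C^0}^{1-k/l}\norm{\varphi}_{C^l}^{k/l}$.

\begin{definition}\label{D:Layer}
Let $A\le1$ and $\delta<L<1$ be fixed powers of $\nu$. Let $X$ be a nonempty union of disjoint closed arcs of length $L$, all within a fixed proper subarc of one component of $\Gamma$. Let $u$ be smooth on $[t_0-L,t_0]\times\ol\Omega$, divergence-free, and zero on $\Gamma$. We say that $u$ \emph{has the layer} $(U,A,\delta,L,X)$ at time $t_0$ if, on that time interval,
\begin{equation}\label{e:L1}
\begin{aligned}
\prt_t^c\prt_s^a\prt_r^bu&\preceq L^{-a-c}(\delta+r)^{-b}&&\text{for }r\le L,\\
\prt_t^c\nabla^au&\preceq L^{-a-c}&&\text{for }r\ge L,
\end{aligned}
\end{equation}
and if
\begin{equation}\label{e:L2}
u(t_0,s,\delta y)-AU(y)\bt\preceq\theta A(1+y)\qquad\text{for }s\in X,\ \delta y\le L .
\end{equation}
\end{definition}

Thus $\delta$ is the width of the layer, and $L$ is the distance over which it looks like a parallel flow. The definition retains nothing about the coarser layers except \eqref{e:L1}.

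\section{An unstable Prandtl layer}\label{S:First}

\noindent
For $l\ge0$ put
\[
I_l(y)=\frac1{l!}\int_y^\infty(z-y)^le^{-z^2/4}\,dz,\qquad
P_l=1-\frac{I_{2l}}{I_{2l}(0)},\qquad\gamma_l=\frac{4l+1}{4l+4}.
\]
Then $t^lP_l(r/\sqrt{\nu t})$ is the Stokes layer under the slip $t^l$. By Lemmas~\ref{L:ODE} and~\ref{L:Tollmien}, the profile $P_l-\gamma_lP_{l+1}$ is unstable.

\begin{prop}\label{P:First}
Assume \eqref{e:R}, let $N\ge1$, and let $\eta<1/(2m+4)$. There is an $F$ with $\norm{F}_{C^N([0,\theta]\times\ol\Omega)}\le\nu^{N+1}$, vanishing to order $N$ at $t=0$, such that the solution to $(NS)$ with force $f+F$ satisfies $|u|\le2\norm{u_0}_{L^\infty}+o(1)$ for $t\le\theta$. At time $\theta$ this solution has a layer with an unstable profile and with
\[
A=\theta^{m+1},\qquad\delta=\sqrt{\nu\theta},\qquad L=|X|=\theta^2 .
\]
\end{prop}

\begin{proof}
We use the small-time expansion that goes back to Blasius \cite{Blasius}. Put $\xi=\sqrt{\nu t}$ and $Y=r/\xi$. Multiplied by $t$, the equation reads
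\[
t\prt_tu+t\,u\cdot\nabla u-\xi^2\Delta u+\nabla q=tf .
\]
We seek formal series
\[
u=\sum_{i,j\ge0}t^i\xi^j\big\{v_{ij}(x)+\nabla^\perp[\xi\beta_{ij}(s,Y)]\big\},\qquad
q=\sum_{i,j\ge0}t^i\xi^j\big\{q_{ij}(x)+\xi\pi_{ij}(s,Y)\big\}.
\]
Here $\dv v_{ij}=0$, $v_{00}=u_0$, $q_{00}=0$, and $\beta_{ij},\pi_{ij}$ are smooth in $s$ with values in $\cS$. We expand $f$ in powers of $t$. Any smooth function that multiplies a rapidly decreasing one is expanded in powers of $r=\xi Y$. At order $t^i\xi^j$ we obtain
\begin{gather*}
(i+\tfrac j2)v_{ij}+\nabla q_{ij}=\cdots,\qquad
v_{ij}\cdot\bn|_\Gamma=\prt_s\beta_{i,j-1}(s,0),\\
(i+\tfrac j2-\tfrac12Y\prt_Y-\prt_Y^2)\,\prt_Y\beta_{ij}=\cdots,\qquad
\prt_Y\beta_{ij}(s,0)=-v_{ij}\cdot\bt|_\Gamma,\\
\prt_Y\pi_{ij}=\cdots,
\end{gather*}
where $\beta_{i,-1}=0$ and the dots are determined by coefficients with smaller $i+j$. The one term for which this needs checking is $t(u\cdot\bn)\xi^{-1}\prt_Y$. It produces no negative power of $\xi$, since $v_{i0}\cdot\bn=0$ on $\Gamma$. It involves $v_{i-1,j+1}$ only through its normal trace, which is $\prt_s\beta_{i-1,j}(s,0)$.

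For $(i,j)\ne(0,0)$ the first line is a Neumann problem for $q_{ij}$, solvable because the prescribed normal trace has mean zero. The second line is solved by Lemma~\ref{L:ODE}. We recover $\beta_{ij}$ and $\pi_{ij}$ by integrating from $Y=\infty$.

Keep the terms with $i+j\le M$, and multiply the $\beta_{ij}$ and $\pi_{ij}$ by $\zeta(r/r_0)$. Then subtract
\[
\nabla^\perp\Big[\zeta(r/r_0)\sum_{i+j=M}t^i\xi^{j+1}\beta_{ij}(s,0)\Big].
\]
The resulting field $u$ is divergence-free and vanishes on $\Gamma$. Let $F=\cN(u)+\nabla q/t-f$. By Taylor's theorem, $tF$ consists of terms of total degree at least $M$ in $(t,\xi)$. Since $t,\xi\le\sqrt t$,
\[
|\prt_t^c\nabla^aF|\le Ct^{M/2-1-c}\xi^{-a}\le Ct^{M/2-1-N}\nu^{-N/2}\qquad(a+c\le N).
\]
For $t\le\theta$ and large $M$ this gives the claims about $F$. We have $u(t)\to u_0$ in $L^2$ as $t\to0$, and $\norm{\nabla u}_{L^2}^2\le C/\xi$ is integrable in time. So $u$ is the solution with force $f+F$. Its term of order $(0,0)$ gives the bound on $|u|$, and \eqref{e:L1} is immediate from the form of $u$.

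It remains to find the profile. The terms with $j=0$ are the Taylor series of $\ol u$ and of the solution to Prandtl's equation. The nonlinearity in that equation is quadratic, so it first contributes at order $t^{2m+1}$. If $m=0$, that contribution carries the factor $a_0a_0'$. Hence, for $r\le\theta^2$,
\begin{multline*}
u=\big\{t^ma_mP_m(Y)+t^{m+1}a_{m+1}P_{m+1}(Y)\big\}\bt\\
+O\big(t^{m+1}|a_m|+t^{m+2}+\xi(1+Y)\big).
\end{multline*}
By \eqref{e:R} there is an $s_\nu=s_0+O(\theta)$ with $a_m(s_\nu)=-\theta a_{m+1}(s_0)/\gamma_m$. Let $X$ be the arc of length $\theta^2$ centered at $s_\nu$. At $t=\theta$ we have $\xi=\delta\le\theta^{m+2}$, so \eqref{e:L2} holds with the unstable profile
\[
U=-\gamma_m^{-1}a_{m+1}(s_0)\,(P_m-\gamma_mP_{m+1}).\qedhere
\]
\end{proof}

\section{A sublayer can have almost any profile}\label{S:Profiles}

\noindent
Let $U$ be a profile. For $k\ne0$ let $\Delta_k=\prt_y^2-k^2$ on $(0,\infty)$, with the Dirichlet condition. In vorticity form, the Euler equations linearized about $U$ at wave number $k$ are generated by
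\[
\sR_k=-ikU+ikU''\Delta_k^{-1}.
\]
On $L^2(0,\infty)$ this is a bounded skew-adjoint operator plus a compact one. Its spectrum off the imaginary axis therefore consists of isolated eigenvalues, which are the numbers $\lambda$ in \eqref{e:Rayleigh}. Let $\sigma(k)\ge0$ be the largest real part in the spectrum, and put $\sigma(0)=0$. By conjugation, $\sigma(-k)=\sigma(k)$.

Under perturbations that are small in norm, the spectrum is upper semicontinuous and isolated eigenvalues persist. Hence $\sigma$ is continuous on $(0,\infty)$, and \emph{the unstable profiles form an open set}. The kernel of $\Delta_k^{-1}$ is bounded by $ye^{-|k||y-z|}$, and $\norm{\Delta_k^{-1}}\le k^{-2}$, so
\[
\sigma(k)\le\norm{kU''\Delta_k^{-1}}\le C\min(|k|^{1/2},|k|^{-1}).
\]
Thus $\sigma_*=\max\sigma$ exists, and it is positive when $U$ is unstable.

The operator $\Delta_k^{-1}$ preserves $\cS$. If $\re\lambda>0$, then a nonzero solution $\phi$ to \eqref{e:Rayleigh} lies in $\cS$, and $\phi'(0)\ne0$ by uniqueness for ordinary differential equations. We normalize it so that $\phi'(0)=1$. Also, for every $\eps>0$,
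\begin{equation}\label{e:Semigroup}
\norm{(1+y)^le^{t\sR_k}\varpi_0}_{H^b}\le C_{k,l,b,\eps}\,e^{(\sigma(k)+\eps)t}\norm{(1+y)^l\varpi_0}_{H^b}\qquad(t\ge0).
\end{equation}
For $l=b=0$ this is the spectral radius formula. In general, apply $(1+y)^l\prt_y^b$ to $(\prt_t+ikU)\varpi=ikU''\Delta_k^{-1}\varpi$ and use induction on $b$. The commutator contains fewer than $b$ derivatives of $\varpi$, and the right-hand side is bounded by $C\norm{\varpi}_{H^{\max(b-2,0)}}$.

A growing mode with slip $e^{ikz+\lambda t}$ has beneath it the Stokes layer $1-e^{-\sqrt\lambda\,Y}$. We will excite several modes at once. Call $V$ a \emph{daughter} of the unstable profile $U$ if
\begin{equation}\label{e:Daughter}
V(Y)=\re\sum_{j\in J}c_j\big(1-e^{-\mu_jY}\big),\qquad\mu_j=\sqrt{\lambda_j},\quad\re\mu_j>0 .
\end{equation}
Here $J$ is a finite set of positive integers, $c_j\in\mathbb C$, and, for some $k_0>0$, each $\lambda_j$ is an eigenvalue of $\sR_{jk_0}$ with $\re\lambda_j=\sigma(jk_0)>\sigma_*/2$.

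\begin{lemma}\label{L:Dense}
The daughters of an unstable profile are dense in the space of all profiles. In particular, every unstable profile has an unstable daughter $V$ with $V'(0)\ne0$.
\end{lemma}

\begin{proof}
For each rational $k>0$ with $\sigma(k)>\sigma_*/2$, choose an eigenvalue of $\sR_k$ with real part $\sigma(k)$. Since $\sigma$ is continuous and tends to zero at $0$ and $\infty$, these real parts are dense in $[\sigma_*/2,\sigma_*]$, and the chosen eigenvalues are bounded. Their square roots $\mu$ therefore accumulate at a point of the open right half-plane.

A continuous linear functional on $\cS$ is a tempered distribution supported in $[0,\infty)$. If it annihilates every such $e^{-\mu Y}$, then its Laplace transform vanishes identically, so it is zero. By the Hahn--Banach theorem, these exponentials span a dense subspace of $\cS$. Given a profile, approximate its derivative by a finite combination of them, take the real part, and integrate from $0$. The result has the form \eqref{e:Daughter}, because finitely many rationals are integer multiples of a common $k_0$. Finally, the unstable profiles with nonzero slope at $0$ form a nonempty open set.
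\end{proof}

\section{Each layer produces the next}\label{S:Step}

\begin{prop}\label{P:Step}
Suppose that $u$ has the layer $(U,A,\delta,L,X)$ at time $t_0$, with $U$ unstable, and that
\begin{equation}\label{e:Sep}
h:=\Big(\frac{\nu}{A\delta}\Big)^{1/2}\le\theta^2A^2,\qquad\frac\delta L\le\theta^2A^2 .
\end{equation}
Let $V$ be a daughter of $U$ and let $N\ge1$. Then there are a smooth divergence-free field $w\preceq\theta A$, vanishing on $\Gamma$, and a smooth function $p$, both zero for $t\le t_0-L$, such that
\[
\norm{\cN(u+w)-\cN(u)+\nabla p}_{C^N([t_0-L,t_0]\times\ol\Omega)}\le\nu^{N+1}.
\]
At time $t_0$ the field $u+w$ has the layer $(V,\theta A,h\delta,\theta\delta,X')$, where $X'\subseteq X$ and $|X'|\ge c\theta|X|$.
\end{prop}

\begin{proof}
Let $k_0$, $J$, $c_j$, $\lambda_j$, $\mu_j$ be as in \eqref{e:Daughter}, and let $\phi_j$ be the corresponding normalized solutions to \eqref{e:Rayleigh}.

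\Step{Step 1: Rescaling.}
We measure lengths in units of $\delta$, velocities in units of $A$, and time from $t_0$ in units of $\delta/A$. We keep the letters $t$ and $u$, and write $(z,y)=(s,r)/\delta$ and $\Lambda=L/\delta$. The viscosity is now $h^2$. We work on
\[
-S\le t\le0,\qquad S=K\log(1/\nu),
\]
where the constant $K$ will be chosen in Step 4. By \eqref{e:Sep}, this lies within the interval on which \eqref{e:L1} holds. Note that $\prt_z\bt$, $\prt_z\bn$, and $(g-1)/y$ are $O(\delta)$, and that $\delta\le\Lambda^{-1}$.

Let $\cO$ be the algebra of functions on the rescaled domain that satisfy
\[
\prt_t^c\prt_z^a\prt_y^b\varphi\preceq\Lambda^{-a}(1+y)^{-b}\ \ (y\le\Lambda),\qquad
\prt_t^c\nabla^a\varphi\preceq\Lambda^{-a}\ \ (y\ge\Lambda).
\]
Then $u\in A^{-1}\cO$ and $\prt_tu\in A^{-2}\Lambda^{-1}\cO\subseteq\theta\cO$. Since $S\preceq1$, the bound \eqref{e:L2} extends to $-S\le t\le0$. The interpolation principle, on unit boxes in $(t,z/\Lambda,y)$, now gives
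\begin{equation}\label{e:Frozen}
\prt_t^c(\Lambda\prt_z)^a\prt_y^b\big(u-U(y)\bt\big)\preceq\theta(1+y)\qquad(z\in X/\delta,\ y\le\Lambda).
\end{equation}
If $v\in\cO$ is divergence-free and tangent to the boundary, then $g\,v\cdot\bn=-\int_0^y\prt_z(v\cdot\bt)$. Therefore
\begin{equation}\label{e:Tangent}
v\cdot\bn\in(y/\Lambda)\,\cO\ \text{ on }\{y\le\Lambda\},\qquad
v\cdot\nabla\varphi\in\Lambda^{-1}\cO\ \text{ for all }\varphi\in\cO .
\end{equation}
This applies in particular to $v=Au$.

Choose $\chi(z)$ supported in $X/\delta$, equal to $1$ on the middle half of each arc, with $(\Lambda\prt_z)^a\chi=O(1)$.

\Step{Step 2: A class of corrections.}
Let $\cD$ be the class of functions $\varphi(t,z,Y)$, defined for $z\in\Gamma/\delta$ and $Y\ge0$, with $Y^l\prt_t^c(\Lambda\prt_z)^a\prt_Y^b\varphi\preceq1$. For $j\in\mathbb Z$ put
\[
\sigma_j=\max\{\sigma(jk_0),\sigma_*/2\},\qquad\rho_j=e^{\sigma_jt},\qquad e_j=\rho_je^{ijk_0z}.
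\]
Let $\cA$ be the class of finite sums, over a range independent of $\nu$,
\begin{equation}\label{e:Class}
\sum_je_j\big\{G_j+H_j(t,z,y/h)\big\},
\end{equation}
in which $G_0\in\cO$, $G_j=G_j(t,z,y)\in\cD$ for $j\ne0$, and $H_j\in\cD$. We require that all coefficients vanish for $t\le1-S$, that those with $j\ne0$ vanish for $z\notin\supp\chi$, and that all terms except $G_0$ vanish for $y\ge\Lambda$. To meet the last requirement, stream functions and pressures built from $\cD$ are always multiplied by $\zeta(y/\Lambda)$. This changes them in $\cD$ by less than any power of $\nu$, and we do not display it.

Since $\sigma_j+\sigma_{j'}\ge\sigma_*\ge\sigma_{j+j'}$ and $t\le0$, the quotient $\rho_j\rho_{j'}/\rho_{j+j'}$ is bounded with all its derivatives. It follows that $\cA$ is an algebra. It is also stable under multiplication by $\cO$.

Let $\cV$ consist of the divergence-free vector fields \eqref{e:Class} that vanish on the boundary and for which $H_j\cdot\bn$ and $G_j\cdot\bn|_{y=0}$ satisfy their bounds with an extra factor $h$. Then
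\begin{equation}\label{e:Product}
w\cdot\nabla w'\in\cA\qquad\text{for }w,w'\in\cV .
\end{equation}
Indeed, the only singular term is $h^{-1}(w\cdot\bn)\prt_YH'_{j'}$, where $Y=y/h$. By Taylor's formula, $h^{-1}(G_j\cdot\bn)(t,z,hY)$ and its derivatives in $(t,z/\Lambda,Y)$ are $\preceq1+Y$, and this growth is absorbed by $\prt_YH'_{j'}$.

\Step{Step 3: An approximate inverse.}
Let $\cM w=\prt_tw+u\cdot\nabla w+w\cdot\nabla u-h^2\Delta w$. We claim that for every vector field $F\in\cA$ there are $w\in\cV$ and $p$, vanishing for $t\le1-S$, with
\begin{equation}\label{e:Inverse}
\cM w+\nabla p-F\in\theta\cA .
\end{equation}
If $F$ is real we may take real parts. By linearity it is enough to treat $F=e_j(G+H)$. Put $k=jk_0$, and let superscripts $1$ and $2$ denote components along $\bt$ and $\bn$.

\emph{The term $G$, for $j\ne0$.} Regard the variable $z$ in $G$ as a parameter, and solve
\[
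\prt_t\varpi=\sR_k\varpi+\rho_j(\prt_yG^1-ikG^2),\qquad\varpi(-S)=0 .
\]
For every $\eps>0$,
\[
\int_{-S}^te^{(\sigma(k)+\eps)(t-t')}\rho_j(t')\,dt'\le S\nu^{-K\eps}\rho_j(t).
\]
So \eqref{e:Semigroup} gives $\psi:=\Delta_k^{-1}\varpi\in\rho_j\cD$. The equation for $\varpi$ is the curl of the system
\[
(\prt_t+ikU)\prt_y\psi-ikU'\psi+ik\pi=\rho_jG^1,\qquad
-ik(\prt_t+ikU)\psi+\prt_y\pi=\rho_jG^2 .
\]
Hence, if we define $\pi\in\rho_j\cD$ by the first equation, the second holds as well. Put $w^o=\nabla^\perp(e^{ikz}\psi)$ and $p^o=e^{ikz}\pi$. Each term of $\cM w^o+\nabla p^o-e_jG$ contains a $z$-derivative of $\psi$ or $\pi$, the curvature, the viscosity $h^2$, or the difference $u-U\bt$. These contribute factors $\Lambda^{-1}$, $\delta$, $h^2$, and, by \eqref{e:Frozen}, $\theta$. Powers of $y$ are absorbed by the rapid decay. Thus
\begin{equation}\label{e:Outer}
\cM w^o+\nabla p^o-e_jG\in\theta\cA .
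\end{equation}

\emph{The term $G$, for $j=0$.} Here the pressure is not localized, and we use the Leray projector of the whole domain:
\[
w^o=\int_{-S}^t\rho_0\,\PP G\,dt',\qquad\nabla p^o=\rho_0(G-\PP G).
\]
By Lemma~\ref{L:Leray}, $w^o\in\rho_0\cO$. By \eqref{e:Tangent}, both $u\cdot\nabla w^o$ and $w^o\cdot\nabla u$ lie in $(A\Lambda)^{-1}\rho_0\cO$. So \eqref{e:Outer} holds again.

\emph{The term $H$ and the boundary condition.} In both cases $w^o=e^{ikz}\gamma(t,z)\bt$ on the boundary, with $\prt_t^c(\Lambda\prt_z)^a\gamma\preceq\rho_j$. Solve
\[
(\prt_t-\prt_Y^2)B=\rho_jH^1,\qquad B|_{Y=0}=-\gamma,\qquad B|_{t=-S}=0 .
\]
The data vanish near $t=-S$, so $\prt_t^c(\Lambda\prt_z)^aB$ solves a problem of the same kind, and $Y$-derivatives are recovered from the equation. Weighted norms grow at most polynomially in time under the heat flow, and $\rho_j$ is increasing. Hence $B\in\rho_j\cD$. With $\beta=-\int_Y^\infty B$, put
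\begin{gather*}
w^b=\nabla^\perp\big(he^{ikz}\beta(t,z,y/h)\big),\qquad
w^c=-\nabla^\perp\big(he^{ikz}\beta(t,z,0)\zeta(y)\big),\\
p^b=-he_j\int_{y/h}^\infty H^2\,dY .
\end{gather*}
On the boundary, $w^b$ cancels the tangential trace of $w^o$, and $w^c$ cancels the normal trace of $w^b$. So $w=w^o+w^b+w^c\in\cV$. Clearly $\cM w^c\in(h/A)\cA$, and
\[
(\prt_t-h^2\Delta)w^b+\nabla p^b-e_jH\in h\cA .
\]
Since $u$ vanishes on the boundary, $u\cdot\bt\preceq hY/A$. By \eqref{e:Tangent}, $h^{-1}u\cdot\bn\preceq Y/(A\Lambda)$. Also $\prt_zu\preceq(A\Lambda)^{-1}$, $\prt_yu\preceq A^{-1}$, and $w^b\cdot\bn\in h\cA$. The corresponding bounds hold for derivatives in $(t,z/\Lambda,Y)$. Therefore
\[
u\cdot\nabla w^b+w^b\cdot\nabla u\in A^{-1}(h+\Lambda^{-1})\cA\subseteq\theta\cA .
\]
This proves \eqref{e:Inverse}, with $p=p^o+p^b$.

\Step{Step 4: Iteration.}
Let
\[
\Psi=\chi(z)\re\sum_{j\in J}c_je^{ijk_0z+\lambda_jt}\Big\{\phi_j(y)+\frac h{\mu_j}\big(e^{-\mu_jy/h}-\zeta(y)\big)\Big\}.
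\]
Both $\Psi$ and $\prt_y\Psi$ vanish at $y=0$. Let $\vartheta(t)$ be a translate of a fixed smooth function, with $\vartheta=0$ for $t\le1-S$ and $\vartheta=1$ for $t\ge2-S$. Since $\re\lambda_j=\sigma_j$ for $j\in J$,
\[
W_1:=\theta\vartheta\,\nabla^\perp\Psi\in\theta\cV .
\]
Each term of $\nabla^\perp\Psi$ has the form $w^o+w^b+w^c$ of Step 3, built from solutions of the homogeneous equations for $\varpi$ and $B$. The estimates of Step 3 and \eqref{e:Product} thus give the case $l=1$ of
\begin{equation}\label{e:Iterate}
\cM W_l+W_l\cdot\nabla W_l+\nabla p_l=R+\theta^{l+1}F_l,\qquad F_l\in\cA,\quad W_l\in\theta\cV,
\end{equation}
where $R=\theta\vartheta'\nabla^\perp\Psi$. Given \eqref{e:Iterate}, apply \eqref{e:Inverse} with $F=-F_l$, and add $\theta^{l+1}$ times the resulting pair to $(W_l,p_l)$. By \eqref{e:Product}, this gives \eqref{e:Iterate} with $l+1$ in place of $l$. At every stage,
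\begin{equation}\label{e:Leading}
W_l-W_1\in\theta^2\cV .
\end{equation}

We take $w=AW_l$, in the original variables. The residual in the proposition is then $A^2\delta^{-1}(R+\theta^{l+1}F_l)$. On the support of $R$ we have $\rho_j\le C\nu^{K\sigma_*/2}$. Each derivative in the original variables costs at most $(h\delta)^{-1}=hA/\nu\le\nu^{-1}$. So the $C^N$ norm of the residual is
\[
\preceq\nu^{-N-1}\big(\nu^{K\sigma_*/2}+\theta^{l+1}\big).
\]
This is at most $\nu^{N+1}$ once $K$ and $l$ are large.

\Step{Step 5: The new layer.}
Put $\delta'=h\delta$ and $L'=\theta\delta$. The field $u$ satisfies \eqref{e:L1} with $(\delta',L')$ in place of $(\delta,L)$, because $\delta'<L'<\delta$. So does $w$. Indeed, every derivative of $w$ costs at most $\delta^{-1}$, except for $\prt_r$ on a term $H_j$, which costs $(\delta'+r)^{-1}$ by the rapid decay of $H_j$.

Let $X'$ be the union of those arcs of length $L'$, centered at points of $(2\pi\delta/k_0)\mathbb Z$, that lie in the middle halves of the arcs of $X$. Then $|X'|\ge c\theta|X|$. Return to the rescaled variables, and take $t=0$, $z\in X'/\delta$, and $y=hY\le\theta$. There $\chi=1$, $e^{ijk_0z}=1+O(\theta)$, and $\phi_j'(y)=1+O(\theta)$. Hence $\prt_y\Psi=V(Y)+O(\theta)$ and $\prt_z\Psi=O(\theta)$. Also $u\preceq hY/A\le\theta^2Y$. With \eqref{e:Leading}, this gives
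\[
u+W_l-\theta V(Y)\bt\preceq\theta^2(1+Y),
\]
which is \eqref{e:L2} for the new layer.
\end{proof}

\begin{remark}
Proposition~\ref{P:Step} does not require $t_0$ to be small. With $A=1$, $\delta=\sqrt\nu$, and $L=\theta$, it applies to any Prandtl layer that is regular in the sense of Definition~\ref{D:Layer} and has an unstable profile at one point and one time. The reversal condition \eqref{e:R} is only a means of producing such a layer without assuming analyticity.
\end{remark}

\Part{Theme II: Kato's scale}

\section{The cascade, and a single force}\label{S:Proofs}

\begin{proof}[Proof of Theorem~\ref{T:Cascade}]
Start with the layer of Proposition~\ref{P:First}, whose profile we call $U_0$. Its parameters are $A_0=\theta^{m+1}$, $\delta_0=\sqrt{\nu\theta}$, and $L_0=\theta^2$. By Lemma~\ref{L:Dense}, we can choose successively an unstable daughter $U_{i+1}$ of $U_i$ with $U_{i+1}'(0)\ne0$. Define
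\[
h_i=\Big(\frac\nu{A_i\delta_i}\Big)^{1/2},\qquad A_{i+1}=\theta A_i,\qquad
\delta_{i+1}=h_i\delta_i,\qquad L_{i+1}=\theta\delta_i .
\]
These are powers of $\nu$. For $i\le n$,
\begin{gather*}
A_i=\nu^{O(\eta)},\qquad\delta_i=\nu^{1-2^{-i-1}+O(\eta)},\\
h_i=\nu^{2^{-i-2}+O(\eta)},\qquad\delta_i/L_i=\nu^{2^{-i-1}+O(\eta)},
\end{gather*}
with constants depending only on $m$ and $n$. So, for small $\eta$, condition \eqref{e:Sep} holds for every $i\le n$. We apply Proposition~\ref{P:Step} $n$ times, always at $t_0=\theta$. Since $|X_i|\ge c\theta^{i+2}$, the bounds on $|X_i|$, $A_i$, and $\delta_i$ hold for small $\eta$.

The resulting field $u$ solves ($NS$) on $[0,\theta]$ with a force that differs from $f$ by at most $(n+1)\nu^{N+1}$ in $C^N$. Extend this difference by zero to $t<0$, and by a reflection of order $N$ to $t>\theta$. This defines $f_\nu$, and by uniqueness $u$ is the corresponding solution up to time $\theta$.

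The corrections made after the $i$-th layer has been built are $\preceq\theta A_i$. This gives the bound on $|u|$ and, with \eqref{e:L2}, it gives \eqref{e:Nested}. For the last layer, \eqref{e:L1}, \eqref{e:L2}, and the interpolation principle yield
\[
\omega(\theta,s,\delta_ny)+\frac{A_n}{\delta_n}U_n'(y)\preceq\theta\frac{A_n}{\delta_n}+\frac1{L_n}
\qquad(s\in X_n,\ y\le1).
\]
Since $L_n^{-1}\le\theta A_n/\delta_n$ and $U_n'(0)\ne0$, we obtain \eqref{e:Inner}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Main}]
Put $M=2\norm{u_0}_{L^\infty}+1$. For $0<\eps<\min(T,1/2)$, let $\mathcal G_\eps$ be the set of forces in $C^1([0,T]\times\ol\Omega)$ for which there exist $\nu<\eps$, $t\in(\nu^\eps,\eps)$, and a closed set $X\subseteq\Gamma$ with $|X|>\nu^\eps$, such that
\begin{equation}\label{e:Good}
\begin{aligned}
|u|&<M&&\text{on }[t/2,t]\times\ol\Omega,\\
|\omega(t,s,r)|&>\nu^{-1+\eps}&&\text{for }s\in X,\ 0\le r\le\nu .
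\end{aligned}
\end{equation}
By continuous dependence at fixed viscosity, $\mathcal G_\eps$ is open in $C^1$. We show that $\mathcal G_\eps\cap\cF$ is dense in $\cF$. Fix $f\in\cF$ and $N\ge1$.

First we arrange \eqref{e:R} by an arbitrarily small change of $f$. For $\alpha\in C^\infty(\Gamma)$, the field $E_\alpha=\nabla^\perp(r\alpha(s)\zeta(r/r_0))$ is divergence-free and equals $\alpha\bt$ on $\Gamma$. Adding $t^{i-1}E_\alpha$ to the force leaves $a_0,\dots,a_{i-1}$ unchanged and adds $\alpha/i$ to $a_i$.
\begin{itemize}
\item In case (a) take $m=1$. The function $a_1=(f(0)-\nabla\ol p(0))\cdot\bt$ has mean zero on $\Gamma^0$, so it vanishes at some $s_0$. A small $\alpha$ of mean zero on $\Gamma^0$ makes this zero simple.
\item In case (b) take $m=0$, with $s_0$ the given simple zero.
\item In case (c) all the $a_i$ vanish. Take $m=N+2$, and add $t^{m-1}E_\alpha$ for a small $\alpha$ with a simple zero $s_0$.
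\end{itemize}
In each case a further small term $t^mE_{\alpha'}$ makes $a_{m+1}(s_0)\ne0$. The new force lies in $\cF$, except in case (c), where it agrees with $f$ to order $N$ at $t=0$.

Now choose $n$ with $2^{-n}<\eps$, and apply Theorem~\ref{T:Cascade} with $2^{-n-3}$ in place of $\eps$. For small $\nu$ we have $cA_n/\delta_n>\nu^{-1+\eps}$ and $c\delta_n>\nu$, so $f_\nu\in\mathcal G_\eps$. The force $f_\nu$ is as close as we like to $f$ in $C^N$. It is the sum of an element of $\cF$ and a $C^N$ function that vanishes to order $N$ at $t=0$. The latter is a limit in $C^N$ of smooth functions that vanish near $t=0$, and these belong to $\cF$. Since $\mathcal G_\eps$ is open, density follows.

By Baire's theorem, the forces in $\cF$ that lie in $\mathcal G_{1/l}$ for every integer $l>\max(1/T,2)$ form a dense $G_\delta$ set. For such a force, \eqref{e:Good} holds along a sequence with $\eps\to0$. Then
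\[
\norm{\omega(t)}_{L^p(\Gamma_\nu)}\ge c\nu^{-1+\eps}\nu^{(1+\eps)/p},\qquad
\norm{\omega(t)}_{L^1(\Gamma)}\ge\nu^{-1+2\eps},
\]
which gives all the lower bounds. The upper bounds follow from Lemma~\ref{L:Upper}, because $t/2\ge\nu$ for small $\nu$.
\end{proof}

\section{What this says about the vanishing viscosity limit}\label{S:Open}

\noindent
For compatible data, each of the bounds
\[
\norm{\omega(t)}_{L^\infty(\Omega)}\le C\nu^{-\alpha},\qquad
\norm{\omega(t)}_{L^2(\Gamma_\nu)}^2\le C\nu^{-\alpha},\qquad
\norm{\omega(t)}_{L^1(\Gamma)}\le C\nu^{-\alpha},
\]
holding on $[0,T]$ for some $\alpha<1$, would imply ($VV$) through \eqref{e:Kato}. Theorem~\ref{T:Main} shows that all of them are generically false, in every smooth bounded planar domain and on every time interval. This is so even for a fluid that starts from rest, and even if $C$ and $\alpha$ are allowed to depend on the data.

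On the other hand, we follow the innermost layer only for a time $\nu^{1-o(1)}$. That is far too short to affect the integrals in \eqref{e:Kato}, so our results are consistent with ($VV$). A counterexample along these lines would have to remove the factors $\nu^{o(1)}$ and sustain the cascade for a total time of order one. The force also plays an essential part, since it supplies the seed of each instability and absorbs the errors. We do not know whether Theorem~\ref{T:Main} has an analog with $f=0$ and generic $u_0$.

\appendix
\section{Four lemmas}

\begin{lemma}\label{L:ODE}
Let $l\ge0$ be an integer.
\begin{enumerate}
\item[(i)] For $G\in\cS$, the equation $\frac l2B-\frac12yB'-B''=G$ has a unique solution in $\cS$ with a given value of $B(0)$, depending continuously on the data. For $G=0$ it is a multiple of $I_l$.
\item[(ii)] The profile $U=P_l-\gamma_lP_{l+1}$ has $U'>0$, and there is a $y_0>0$ with $U''(y_0)=0$ and $U'''(y_0)<0$.
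\end{enumerate}
\end{lemma}

\begin{proof}
Put $I_{-1}=e^{-y^2/4}$ and $I_{-2}=\frac y2e^{-y^2/4}$. Then $I_l'=-I_{l-1}$, and integration by parts gives $lI_l+yI_{l-1}=2I_{l-2}$. So $I_l$ solves the homogeneous equation, and $I_l(0)>0$. Extend $G$ to a Schwartz function on $\R$. A particular solution in the Schwartz class is given by
\[
\widehat B(k)=\int_0^1t^{(l-1)/2}e^{-(1-t)k^2}\widehat G(\sqrt t\,k)\,dt .
\]
Uniqueness follows on multiplying the equation by $B$ and integrating.

For (ii), write $I_l=\frac1{l!}e^{-y^2/4}\int_0^\infty z^le^{-z^2/4-yz/2}\,dz$. The ratio $R_l=I_l/I_{l-2}$ has negative derivative on $(0,\infty)$ and tends to $0$ at infinity. For $l=0,1$ this is clear. For $l\ge2$, the ratio is a positive multiple of the mean of $z^2$ with respect to the weight $z^{l-2}e^{-z^2/4-yz/2}$, and the derivative of that mean is $-\frac12\operatorname{Cov}(z,z^2)<0$. By the recurrence, $R_l(0)=2/l$, which is infinite if $l=0$. Hence
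\[
I_{2l}(0)\,U'=I_{2l-1}\big(1-(l+\tfrac14)R_{2l+1}\big),\qquad
I_{2l}(0)\,U''=I_{2l-2}\big((l+\tfrac14)R_{2l}-1\big).
\]
Both claims follow from $l<l+\frac14<l+\frac12$.
\end{proof}

The next lemma is a form of Tollmien's inflection point theorem \cite{Tollmien}; see Lin \cite{Lin} for rigorous and more general results of this type. We include a proof on the half-line, by the usual perturbation of a neutral mode.

\begin{lemma}\label{L:Tollmien}
Let $U$ be a profile with $U'>0$, and suppose that $U''(y_0)=0$ and $U'''(y_0)<0$ at some $y_0>0$. Then $U$ is unstable.
\end{lemma}

\begin{proof}
Let $c_0=U(y_0)$ and $Q=-U''/(U-c_0)$. Then $Q\in\cS$ and $Q(y_0)>0$. Let $\mathfrak q$ be the quadratic form of $-\prt_y^2-Q$ on $H^1_0$. This operator annihilates $U-c_0$, so $\varphi_R=(U-c_0)_+\zeta(y/R)$ has $\mathfrak q(\varphi_R)=O(1/R)$. If $\varphi\in C_c^\infty(0,\infty)$ and $\varphi(y_0)=1$, then for large $R$,
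\[
\mathfrak q(\varphi_R+\eps\varphi)=O(1/R)-2\eps U'(y_0)+\eps^2\mathfrak q(\varphi),
\]
which can be made negative. So $-\prt_y^2-Q$ has a lowest eigenvalue $-k_1^2<0$. Its eigenfunction $\phi_1$ is positive, and we normalize it by $\phi_1\sim e^{-k_1y}$ at infinity.

Let $k^2=k_1^2-\eps$ and $c=c_0+\eps z$, with $z$ in a compact subset of the open upper half-plane. Let $\phi\sim e^{-ky}$ solve $\phi''=(k^2+U''/(U-c))\phi$. It is holomorphic in $z$. The potential $U''/(U-c)$ is bounded by $C|Q|$ and tends to $-Q$ almost everywhere as $\eps\to0$, and hence in $L^1$. By the Volterra equation for $\phi$, we have $\phi\to\phi_1$ in $W^{1,\infty}$. Integrating the derivative of the Wronskian gives
\[
\frac{\phi(0)\phi_1'(0)}{\eps}=-\int_0^\infty\phi\phi_1-z\int_0^\infty\frac{Q\phi\phi_1}{U-c}
\ \longrightarrow\ -\int_0^\infty\phi_1^2-zD,
\]
locally uniformly in $z$. By Plemelj's formula, $\im D=\pi Q(y_0)\phi_1(y_0)^2/U'(y_0)>0$. The limit therefore has a zero with $\im z>0$. By Hurwitz's theorem, so does $\phi(0)$ for small $\eps>0$. This gives \eqref{e:Rayleigh} with $\lambda=-ikc$.
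\end{proof}

\begin{lemma}\label{L:Leray}
In the notation of Section~\ref{S:Step}, $\PP$ maps vector fields in $\cO$ to $\cO$.
\end{lemma}

\begin{proof}
Let $Z$ stand for any of the vector fields
\[
\zeta(y/\Lambda)\Lambda\prt_z,\qquad\zeta(y/\Lambda)y\prt_y,\qquad
(1-\zeta(y/\Lambda))\Lambda\prt_{x_i}\quad(i=1,2).
\]
They are tangent to the boundary, and $\nabla^aZ=O(\Lambda^{1-a})$. A function lies in $\cO$ exactly when every word in $\prt_t$, $\nabla$, and the $Z$, applied to it, is $\preceq1$. The projector commutes with $\prt_t$. It is bounded on $L^p$ for $1<p<\infty$ \cite{FM}, with a norm that does not change when the domain is dilated.

Let $G\in\cO$ and $v=\PP G=G-\nabla q$. Up to sign, the field $Zv-v\cdot\nabla Z+(\dv Z)v$ equals $\nabla^\perp\det(Z,v)$. Since $\det(Z,v)$ vanishes on the boundary, this field is fixed by $\PP$. Also, $Z\nabla q+(\nabla Z)^T\nabla q=\nabla(Zq)$ is annihilated by $\PP$. Therefore
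\[
Z\PP G=\PP(ZG+M_1G+M_2\PP G)+M_3\PP G,
\]
where the matrices $M_i$ are linear in $\nabla Z$. By induction on $l$, the projector is bounded, uniformly in $\nu$, in the norm $\sum_{|\alpha|\le l}\norm{Z^\alpha\,\cdot\,}_{L^p}$.

Near the boundary, the equations $\dv v=0$ and $\curl v=\curl G$ express $\prt_yv$ in terms of $\prt_zv$, $v$, and $\curl G$. By induction on the number of normal derivatives, every word in $\prt_t,\nabla,Z$ applied to $v$ has $L^p$ norm $\preceq|\Omega/\delta|^{1/p}$. Sobolev's inequality on unit balls gives the same bound in $L^\infty$. Since $p$ can be taken arbitrarily large, $v\in\cO$.
\end{proof}

\begin{lemma}\label{L:Upper}
Let $f\in C^1([0,T]\times\ol\Omega)$, $\nu<\min(t,1)$, and suppose that $|u|\le M$ on $[t-\nu,t]\times\Omega$. Then for every $p\in(2,\infty)$,
\[
\norm{\nabla u(t)}_{L^\infty}\le C(p,M,\norm{f}_{L^\infty},\Omega)\,\nu^{-1-2/p}.
\]
\end{lemma}

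\begin{proof}
The Stokes semigroup $e^{-t\mathsf A}$ is bounded and analytic on $\PP L^p$, and the domain of $\mathsf A$ lies in $W^{2,p}$ \cite{Giga}. With the Gagliardo--Nirenberg inequality, this gives
\[
\norm{\nabla e^{-t\mathsf A}\PP v}_{L^p}\le Ct^{-1/2}\norm{v}_{L^p},\qquad
\norm{\nabla e^{-t\mathsf A}\PP v}_{L^\infty}\le Ct^{-1/2-1/p}\norm{v}_{L^p}.
\]
Start Duhamel's formula at $t_1=t-c\nu$, with $c\le1$, and let
\[
E=\sup_{t_1<t'\le t}(\nu(t'-t_1))^{1/2}\norm{\nabla u(t')}_{L^p}.
\]
The first estimate gives $E\le C(M+\norm f_{L^\infty})+CMc^{1/2}E$, so $E$ is bounded once $c$ is small. The second then gives
\[
\norm{\nabla u(t)}_{L^\infty}\le C\nu^{-1-\frac2p}
+C\int_{t_1}^t(\nu(t-t'))^{-\frac12-\frac1p}(\nu(t'-t_1))^{-\frac12}\,dt'\le C\nu^{-1-\frac2p}.\qedhere
\]
\end{proof}

\end{document}
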